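\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,hyperref}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}\newcommand{\F}{\mathbb{F}}
\newcommand{\calO}{\mathcal{O}}\newcommand{\calC}{\mathcal{C}}\newcommand{\calE}{\mathcal{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\vol}{\widehat{\operatorname{vol}}}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\PGL}{PGL}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}\newtheorem{question}{Question}

\begin{document}
\title{A converse to Eichler--Shimura for curves of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

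\begin{abstract}
The Jacobian of an Atkin--Lehner quotient $X_0(D,N)/W$ of a Shimura curve is isogenous to a large factor of $J_0(DN)$. We prove a converse. A curve over $\Q$ of large genus $g$ whose Jacobian is isogenous to a factor of $J_0(N)$, with $N\le g^{1+\eta}$ squarefree, is uniformized by an arithmetic group from a quaternion algebra over $\Q$. In particular, this holds for every curve with the $L$-function of an Atkin--Lehner quotient of large squarefree level. The proof uses Arakelov theory to lift the Frobenius correspondence to characteristic zero.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and motivation}
By the work of Eichler, Shimura, Jacquet and Langlands, the Jacobian of $X_0(D,N)/W$ is isogenous to an explicit factor of $J_0(DN)$. Equations for these curves are rarely available, so this isogeny class is the main source of information about them. Assaf and Hashimoto \cite{AH} use it, through point counts and Weil polynomials, in their study of hyperelliptic quotients. They note that such tests cannot distinguish a curve from the others in its isogeny class.

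Ad\v{z}aga, P\u{a}durariu and Saia \cite{APS} determined when two Atkin--Lehner quotients of squarefree level have isogenous Jacobians. Baker, Gonz\'alez-Jim\'enez, Gonz\'alez and Poonen \cite{BGGP} studied the curves dominated by modular curves. In both works, the curve is tied to a modular or Shimura curve from the outset. We ask what the isogeny class alone implies.

\begin{question}
If the Jacobian of a curve $C/\Q$ is isogenous to a large factor of $J_0(N)$, must $C$ be a Shimura curve?
\end{question}

The closest earlier result is due to Ihara \cite{Ihara}. He showed that a curve is uniformized by a lattice in the product of $\operatorname{PSL}_2(\R)$ and a totally disconnected group, \emph{provided} that the union of the graph of Frobenius and its transpose lifts to an unramified correspondence in characteristic zero. In our situation, only the class of this divisor is known to lift. The main task is to lift the divisor.

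\subsection{Results}
Curves are smooth, projective and geometrically connected. Write $h(J)$ for the stable Faltings height and $\mathfrak h$ for the upper half-plane.

\begin{theorem}\label{thm:main}
There are absolute constants $\eta>0$ and $g_*$ with the following property. Let $C/\Q$ be a curve of genus $g\ge g_*$ whose Jacobian $J$ is isogenous over $\Q$ to a factor of $J_0(N)$, where $N\le g^{1+\eta}$. Assume that $N$ is squarefree, or that $h(J)\le g^{1+\eta}$.

Then there are an indefinite quaternion algebra $B$ over $\Q$ with maximal order $\calO$, a prime $\ell$ split in $B$, and a group $\Lambda\subset B^\times_{>0}/\Q^\times$ commensurable with the image of $\calO[1/\ell]^1$, such that
\[ C(\CC)\simeq \Gamma\backslash\mathfrak h\ \cup\ \{\text{cusps}\}, \]
where $\Gamma$ is the stabilizer in $\Lambda$ of a vertex of the tree of $\PGL_2(\Q_\ell)$. The group $\Lambda$ is transitive on vertices, and the resulting Hecke correspondence of degree $\ell+1$ on $C$ is defined over $\Q$.
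\end{theorem}

Thus $\Gamma$ is an arithmetic Fuchsian group commensurable with $\calO^1$, and $C$ is a Shimura curve in Ihara's sense. If $B=M_2(\Q)$, then $\Gamma$ is a congruence subgroup, by the theorem of Mennicke and Serre \cite{Serre}. If $B$ is a division algebra, then $\Gamma$ is a congruence subgroup under Serre's congruence subgroup conjecture for $\calO[1/\ell]^1$. We neither prove nor use that conjecture; see \cite{Rap} for recent progress.

\begin{corollary}
For all but finitely many $(D,N,W)$ with $DN$ squarefree, every curve over $\Q$ with the same $L$-function as $X_0(D,N)/W$ satisfies the conclusion of Theorem~\ref{thm:main}.
\end{corollary}

\begin{proof}
By Faltings's isogeny theorem, its Jacobian is isogenous to a factor of $J_0(DN)$. By the genus formula \cite[\S3]{AH}, its genus is $(DN)^{1+o(1)}$.
\end{proof}

Similarly, let $f$ be a newform on $\Gamma_0(N)$, with $N$ large and squarefree, and suppose that $\dim A_f\ge N^{1/(1+\eta)}$. Then every Jacobian in the $\Q$-isogeny class of $A_f$ belongs to such a Shimura curve.

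\subsection{Overall strategy}
The operator $T_\ell$ defines a divisor class on $C\times C$. We subtract from it the part explained by actual curves of small degree. The remainder $R$ gives two nef classes $sH\pm P_R$, where $H$ is the sum of the two rulings and $s=o(g)$.

If $R$ is large, then one of these classes is very negative on the graph of Frobenius modulo $\ell$. Blowing up this graph increases an arithmetic self-intersection number by more than the height of $C$ allows. So $R$ is small. Point counts over $\F_{\ell^j}$ then show that $T_\ell$ is close to a single irreducible curve $Z_\ell$ lifting Frobenius. These curves commute for suitable pairs of primes, which makes them \'etale for an orbifold structure on $C$. Margulis's commensurator theorem finishes the proof.

Nef classes on $C\times C$ are familiar from Vojta's proof of the Mordell conjecture. Our intersection calculus follows Zhang \cite{Zh10}, and our use of point counts follows Drinfeld and Vl\u{a}du\c{t} \cite{DV}.

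\subsection{Overview of paper}
Section~\ref{sec:red} reduces the theorem to a limiting statement. Sections~\ref{sec:ar} and~\ref{sec:tr} collect estimates from Arakelov theory and from point counting. Section~\ref{sec:ht} bounds heights of correspondences, and Section~\ref{sec:bog} proves the main inequality. We lift Frobenius in Section~\ref{sec:lift} and uniformize $C$ in Section~\ref{sec:unif}. Appendix~\ref{app} bounds Faltings heights in a modular isogeny class.

\section{Reduction to a limiting problem}\label{sec:red}

\subsection{Notation}
Let $\xi=K_C/(2g-2)$ and $\calE=\End_\Q(J)\otimes\R$. Write $\dagger$ for the Rosati involution and $\Tr$ for the trace on $H^1$. Put $\ip{S}{S'}=\Tr(S^\dagger S')$, with norm $\|S\|$, and let $\|S\|_\infty$ be the operator norm. For $(n,N)=1$, the operator $T_n\in\calE$ is central and symmetric.

A \emph{correspondence} is a finite sum $Y=\sum c_iZ_i$ with real $c_i>0$, where the \emph{components} $Z_i\subset C\times C$ are distinct $\Q$-irreducible curves dominating both factors. Let $a(Y)$ and $b(Y)$ be its degrees under the projections $p_1$ and $p_2$, and put
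\[ d(Y)=a(Y)+b(Y),\qquad \alpha(Y)=\sum c_i^2\,a(Z_i). \]
The \emph{size} of $Y$ is the maximum of $d(Y)$ and the $d(Z_i)$. We let $Y$ act by $p_{2*}p_1^*$, and also write $Y$ for its class in $\calE$. We have
\begin{gather}
Y\cdot Y'=a(Y)b(Y')+b(Y)a(Y')-\ip{Y}{Y'},\label{eq:int}\\
\|Y\|_\infty\le d(Y),\qquad \|Y\|^2\le 2g\,\alpha(Y)+d(Y)^2.\label{eq:adj}
\end{gather}
The last bound follows from $Z_i\cdot(Z_i+p_1^*K_C)\ge0$, which is adjunction combined with Riemann--Hurwitz. The coefficient of the diagonal $\Delta$ in $Y^\dagger\circ Y$ is at least $\alpha(Y)$. This fact and \eqref{eq:int} also hold in positive characteristic.

\subsection{A sequence of counterexamples}
The following is proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:fal}
If $N$ is squarefree and $A$ is isogenous over $\Q$ to a factor of $J_0(N)$, then $h(A)\le O_\epsilon(N^{1+\epsilon})$.
\end{proposition}

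If Theorem~\ref{thm:main} is false, there is therefore a sequence of counterexamples with $g\to\infty$ and $N,h(J)\le g^{1+o(1)}$. We work along this sequence, and show that its members eventually satisfy the conclusion. Put
\[ m=\Bigl(1+\frac{N+\max(h(J),0)}{g}\Bigr)\log g,\qquad L=m^{100},\qquad s=g/m^{10}. \]
Then $m\to\infty$ and $L=g^{o(1)}$. We write $X\lesssim X'$ for $X\le g^{o(1)}X'$.

\section{Arakelov invariants}\label{sec:ar}

\subsection{Adelic line bundles}
We use adelic line bundles \cite{Zh95} with real coefficients, written additively. Constants, and families of continuous functions indexed by the places, are regarded as metrics on the trivial bundle. A bundle is \emph{nef} if it is semipositive and its height function is nonnegative.

The Hodge index theorem \cite{YZ} gives $M^2\le-|M|^2$ for an integrable $M$ of degree zero on a curve, where $|\cdot|$ is the N\'eron--Tate norm. Expanding $(A+A'-2M)^2\le0$ gives
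\begin{equation}\label{eq:tri}
A\cdot A'\le 2(A\cdot M+A'\cdot M-M^2)
\end{equation}
when $A,A',M$ have degree one and $A,A'$ are nef.

For $S\in\calE$, let $P_S$ be the pullback to $C\times C$ of the canonically metrized Poincar\'e bundle, with height $(S(x-\xi),y-\xi)_{\rm NT}$. Let $Q_S=P_S|_\Delta$, of degree $\Tr S$, and put $Q=Q_1$. We use the following standard properties; see \cite{Zh10}.
\begin{itemize}
\item On a curve $Z$, the degree of $P_S$ is $\ip SZ$.
\item $Q_S$ is nef if $S\ge0$, and $tp_1^*Q_{S^\dagger S}+t^{-1}p_2^*Q\pm2P_S$ is nef for $t>0$.
\item $P_S^2\cdot p_1^*M=-Q_{S^\dagger S}\cdot M$ and $P_S\cdot p_1^*M\cdot p_1^*M'=0$, and symmetrically for $p_2$.
\item $P_S\cdot p_1^*M\cdot p_2^*M'=0$ if the class of $M$ or $M'$ is a multiple of $\xi$.
\item At every place, $-c_1(P_S)^2$ is a nonnegative measure.
\end{itemize}
The last property holds at infinity because $c_1(P_S)$ has only mixed terms. At a finite place, it follows from the description of canonical measures in \cite{Gubler}. Indeed, on a product of two edges of the skeleton the potential is bilinear. At a pair of vertices, the mass of $c_1(P_S)^2$ is the square of a class orthogonal to both rulings. There is no mass elsewhere.

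\subsection{The hyperbolic dualizing sheaf}
Let $\bar\omega$ be $K_C$ with the hyperbolic metric at infinity and the metrics of the stable model at the finite places. Deligne's Riemann--Roch theorem \cite{Deligne} gives
\[ \bar\omega^2\le 12h(J)+6\log\det{}'(\text{Laplacian})+O(g). \]
The heat kernel $K_t$ of $C(\CC)$ dominates that of $\mathfrak h$, and its trace is at least $1$. Using these bounds for $t\le1$ and $t\ge1$ respectively shows that $\log\det'\le O(g)$. Hence $\bar\omega^2\le O(gm)$.

Let $\mu_v=c_1(\bar\omega)_v/(2g-2)$, and let $G_v(x,y)$ be the Green function of $\mu_v$, with mean zero in each variable. We split it as
\begin{equation}\label{eq:green}
G_v=G_v^++k_v-\frac{\delta_{v=\infty}}{2g-2}.
\end{equation}
At infinity, $G_v^+=2\pi\int_0^1K_t\,dt$. At a finite place, $G_v^+(x,y)$ is the length of the common part of the paths from $x$ and $y$ to the skeleton, and $k_v$ is the Green function of the skeleton. In all cases $G_v^+\ge0$, and $k_v$ is a continuous positive semidefinite kernel. Let $\mathbf k$ denote the family of functions $k_v(y,y)$.

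For $y\in C(\overline\Q)$, let $\bar y$ be the divisor $y$ with Green functions $G_v^+(\cdot,y)$. It is effective and semipositive. Comparison with $\mathfrak h$ bounds the regularized value of $G_\infty^+$ on the diagonal from below, so
\begin{equation}\label{eq:ybar}
\bar y^2\ge-h_{\bar\omega}(y)-O(1).
\end{equation}

\begin{lemma}\label{lem:F}
For a large absolute constant $c$, the bundle $F=(\bar\omega+c)/(2g-2)$ is nef and satisfies $1/g\le F^2\ll m/g$. For every nef $A$ on $C$,
\[ Q\cdot A+\mathbf k\cdot A\le 2g\,F\cdot A. \]
In particular, $Q\cdot F+\mathbf k\cdot F\ll m$ and $Q^2\ll gm$.
\end{lemma}

\begin{proof}
Write $F_i=p_i^*F$. For any $c$, the diagonal with Green functions $G_v$ has class
\begin{equation}\label{eq:diag}
\bar\Delta=F_1+F_2-P_1-F^2.
\end{equation}
Restriction to $\Delta$ gives $Q+\mathbf k+\mathbf b=\bar\omega+2F-F^2$, where $\mathbf b\ge-O(1)$ is a function at infinity.

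First take $c=0$. Then $2g\,h_F\ge F^2-O(1)$. Zhang's inequality $F^2\ge2\inf h_F$ now gives $F^2\ge-O(1/g)$, and then $h_{\bar\omega}\ge-O(1)$. All the assertions follow on taking $c$ large.
\end{proof}

\begin{lemma}\label{lem:cube}
For $S\in\calE$ we have $|P_S^3|\ll gm\|S\|_\infty^3$.
\end{lemma}

\begin{proof}
Assume that $\|S\|_\infty=1$. The bundle $A=p_1^*Q+p_2^*Q+P_S$ is nef and geometrically ample. For $t=\|S\|^2/2g\le1$, it is geometrically orthogonal to $P_S+tF_1$. So $(P_S+tF_1)^2\cdot A\le0$ by \cite{YZ}. Expanding gives $P_S^3\le2Q^2+2F\cdot Q$. Apply this to $\pm S$.
\end{proof}

\subsection{The special fiber}
Let $\ell\nmid N$. Then $J$ has good reduction at $\ell$, although $C$ need not. The minimal regular model $\calC/\Z_\ell$ is semistable, and its dual graph is a tree. Let $C_0$ be a geometric component of largest genus, and write its genus as $(1-\varepsilon_\ell)g$.

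\begin{lemma}\label{lem:tails}
We have $\sum_{\ell\nmid N}\varepsilon_\ell\log\ell\ll m$.
\end{lemma}

\begin{proof}
The integral $\int k_\ell(y,y)\,d\mu_\ell$ is half the mean distance between two $\mu_\ell$-random vertices. Every edge has length $\log\ell$. A vertex of genus $g'$ has valence at most $g-g'$, and hence mass at most $1-\varepsilon_\ell/2$. So the integral is at least $\varepsilon_\ell(\log\ell)/4$. Now use $\mathbf k\cdot F\ll m$.
\end{proof}

Suppose that $\varepsilon_\ell<1/2$. Then $C_0$ is defined over $\F_\ell$ and has $\mu_\ell$-mass at least $1-2\varepsilon_\ell$. The rest of the fiber consists of \emph{tails}, each meeting $C_0$ once.

For a correspondence $Y$, let $\bar Y$ be its specialization to $C_0\times C_0$, with fibers discarded. The class of $\bar Y$ is the compression of $Y$ to the orthogonal summand $H^1(C_0)$ of $H^1(C)$. Let $\pi$ denote Frobenius, so that $T_\ell=\pi+\pi^\dagger$ and $\pi\pi^\dagger=\ell$. It preserves $H^1(C_0)$, and we write $\pi_0$ for its part there. For $j\ge0$, let $\Phi_j\subset C_0\times C_0$ be the graph of the $j$-th power of Frobenius, and let $\Phi_{-j}$ be its transpose.

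\section{Trace formulas and point counting}\label{sec:tr}

\subsection{Good primes}
Put $U_{\ell,j}=\ell^{-j/2}T_{\ell^j}$. The Eichler--Selberg formula \cite{MuS} shows that $n^{-1/2}T_n$ has trace
\[ \delta_{n=\square}\,\frac{[\operatorname{SL}_2(\Z):\Gamma_0(N)]}{12\sqrt n}+O(n^{O(1)}N^{2/3}) \]
on $S_2(\Gamma_0(N))$. By positivity, the norm on $J$ is at most the norm on $J_0(N)$. Expanding the square therefore gives
\begin{equation}\label{eq:sieve}
\Bigl\|\sum_\ell c_\ell U_{\ell,j}\Bigr\|^2\ll_j gm\sum_\ell c_\ell^2
\end{equation}
for fixed $j\ge1$ and sums over primes $\ell\nmid N$ of size $g^{o(1)}$. Taking $c_\ell=\Tr U_{\ell,j}$ shows that only $O_j(m^3)$ such primes have $|\Tr U_{\ell,j}|>g/m$.

Call a prime $\ell\in[L,10L]$ \emph{good} if $\ell\nmid N$, $\varepsilon_\ell\le1/m$, $\ell+1$ is not a power of $2$, and $|\Tr U_{\ell,j}|\le g/m$ for $1\le j\le j_*$. If $j_*\to\infty$ slowly enough, all but a proportion $o(1)$ of the primes in $[L,10L]$ are good. For good $\ell$, the spectrum of $U_{\ell,1}$ tends to the semicircle law. In particular,
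\begin{equation}\label{eq:mom}
\|T_\ell\|^2\sim2g\ell,\qquad\|T_\ell^2\|^2\sim4g\ell^2.
\end{equation}

\begin{lemma}\label{lem:norm}
If $Y$ is a correspondence of size at most $L^2$, then $\|Y\|^2=2g\,\alpha(Y)+o(g)$.
\end{lemma}

\begin{proof}
By \eqref{eq:adj}, it suffices to show that $Y'=Y^\dagger\circ Y-\alpha(Y)\Delta$ has trace at least $-o(g)$. This divisor is effective, of size at most $L^4$.

Put $K=L^{100}$, and consider the primes $q\in[K,2K]$ with $q\nmid N$ and $\varepsilon_q\le K^{-1/2}$. There are at least $K^{9/10}$ of them. Modulo such a prime, $\bar Y'$ does not contain $\Phi_{\pm2}$, for reasons of degree. So \eqref{eq:int} gives
\[ \ip{Y'}{\pi^2+\pi^{\dagger2}}\le2q^2L^4+O(q\varepsilon_qgL^4). \]
Since $\pi^2+\pi^{\dagger2}=q(U_{q,2}-1)$, we get $\Tr Y'\ge\ip{Y'}{U_{q,2}}-o(g)$. By \eqref{eq:sieve}, the average over $q$ of the right side is $o(g)$.
\end{proof}

\subsection{Divisors in characteristic $\ell$}
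Let $\ell$ be good. Put $e_j=\ell^{-|j|/2}\Phi_j$. Its class is the unitary operator $(\pi_0/\sqrt\ell)^j$. For fixed $i$ and $j$,
\begin{equation}\label{eq:gram}
\ip{e_i}{e_j}=g\,(2\delta_{i=j}-\delta_{|i-j|=2})+o(g).
\end{equation}

\begin{lemma}\label{lem:DV}
Let $Y$ be an effective real divisor on $C_0\times C_0$, without fibers and of size at most $\ell^4$. Write $Y=\sum_{|j|\le3}y_je_j+Y^\circ$, where $Y^\circ$ contains no $\Phi_j$. Then:
\begin{enumerate}
\item $\sum y_j\ll g^{-1}\max_{|j|\le5}|\ip Y{e_j}|+o(1)$;
\item $\ip{Y^\circ}{e_j}=o(\sqrt g\,\|Y\|+g)$ for each fixed $j$;
\item if $Y$ has size at most $\ell^2$, then $\alpha(Y)\ll\|Y\|^2/g+o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $j$, the inequality $Y^\circ\cdot\Phi_j\ge0$ gives $\ip{Y^\circ}{e_j}\le g^{o(1)}$. By \eqref{eq:gram},
\[ y_{j-2}\le2y_j+g^{-1}|\ip Y{e_j}|+o\Bigl(1+\sum y_i\Bigr). \]
Descending from $j=5$ proves (1).

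For (2), fix $n>\max(5,|j|)$. Let $\Psi=\sum w_ie_i$, where $w_i=1$ for $|i|\le n$ and $w_i$ decreases linearly to $0$ at $|i|=2n$. By \eqref{eq:gram}, we have $\|\Psi\|^2\ll g/n$, and $\ip{e_i}\Psi=o(g)$ for $|i|\le3$. Hence
\[ -\ip{Y^\circ}{e_j}\le-\ip{Y^\circ}\Psi+g^{o(1)}\le O\bigl(\|Y\|\sqrt{g/n}\bigr)+o\Bigl(g+g\sum y_i\Bigr). \]
Use (1), and then let $n\to\infty$.

For (3), apply (1) to $Y^\dagger\circ Y$, noting that $|\ip{Y^\dagger Y}{e_j}|\le\|Y\|^2$.
\end{proof}

\section{Heights of correspondences}\label{sec:ht}

\subsection{Components of small degree}
We first show that correspondences of small degree have small height.

\begin{proposition}\label{prop:c}
If $Z$ is a component with $d(Z)\le L^2$, then $F\cdot Z^\dagger F\lesssim1/g$.
\end{proposition}

\begin{proof}
Write $a=a(Z)$, $b=b(Z)$ and $P=P_Z$. Put $\beta=F\cdot Z^\dagger F$ and $\theta=1+g\beta$. On the normalization $\tilde Z$, we have $\beta=F_1\cdot F_2$. We will apply \eqref{eq:tri} there with $M=P/\|Z\|^2$, so we need a lower bound for $(P|_{\tilde Z})^2$.

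Let $S$ be $Z^\dagger Z$ or $ZZ^\dagger$. Since $\|S\|_\infty\lesssim1$, Lemma~\ref{lem:F} and \eqref{eq:tri} give
\[ Q_S\cdot F\lesssim1,\qquad Q_S\cdot Z^\dagger F\lesssim\theta. \]
Give $Z$ the Green functions $G_{Z,v}(x,y)=\sum_{x'\in Zx}G_v(x',y)$. By \eqref{eq:diag}, its class is
\[ \widehat Z=p_1^*(Z^\dagger F)+aF_2-P-p_2^*M_0-aF^2, \]
where $M_0$ is the flat bundle with height $(Z\xi-a\xi,y-\xi)_{\rm NT}$. The Hodge index theorem gives $|Z\xi-a\xi|^2\le2a\beta$ and $-(Q_S-\Tr(S)F)^2\lesssim g$. By Cauchy--Schwarz, $|Q_S\cdot M_0|\lesssim\sqrt\theta$. Together with Lemma~\ref{lem:cube}, these bounds give
\[ -P^2\cdot\widehat Z\lesssim g+\theta. \]

Next, with $\nu_v=-c_1(P)_v^2\ge0$, we have
\[ (P|_{\tilde Z})^2=P^2\cdot\widehat Z+\sum_v\int G_{Z,v}\,d\nu_v. \]
The marginals of $\nu_v$ are $c_1(Q_{Z^\dagger Z})_v$ and $c_1(Q_{ZZ^\dagger})_v$. In \eqref{eq:green}, use $G_v^+\ge0$ and $|k_v(x,y)|^2\le k_v(x,x)k_v(y,y)$. Cauchy--Schwarz and Lemma~\ref{lem:F} then give
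\[ -\sum_v\int G_{Z,v}\,d\nu_v\le(\mathbf k\cdot ZQ_{Z^\dagger Z})^{1/2}(a\,\mathbf k\cdot Q_{ZZ^\dagger})^{1/2}+\frac{a\|Z\|^2}{2g-2}\lesssim g\sqrt\theta. \]

On $\tilde Z$ we also have $F_1\cdot P=F\cdot Q_{Z^\dagger Z}\lesssim1$, and likewise for $F_2$. By Lemma~\ref{lem:norm}, $\|Z\|^2\ge g$. Now \eqref{eq:tri}, with $A=F_1/a$ and $A'=F_2/b$, gives $\theta\lesssim1+\sqrt\theta+\theta/g$. Hence $\theta\lesssim1$.
\end{proof}

\subsection{Two consequences}
The point of the next bound is that it involves $\alpha(Y)$, which can be much smaller than $\|Y\|_\infty^2$.

\begin{proposition}\label{prop:cost}
If $Y$ has size at most $L^2$, then $F\cdot Q_{Y^\dagger Y}\ll m\,\alpha(Y)+o(1)$.
\end{proposition}

\begin{proof}
Write $Y=\sum c_iZ_i$ and $n=a(Y)$. Let $y\in C(\overline\Q)$ lie outside a suitable finite set. The divisors $Z_i\bar y$ are effective and semipositive, and have no common points. So $Z_i\bar y\cdot Z_j\bar y\ge0$ for $i\ne j$.

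On $\tilde Z_i$, put $E=p_1^*\bar y$. Then $p_2^*p_{2*}E-E$ is effective and has no point in common with $E$. So $(Z_i\bar y)^2\ge E^2=a(Z_i)\bar y^2$. Therefore $(Y\bar y)^2\ge\alpha(Y)\bar y^2$.

By the Hodge index theorem and \eqref{eq:ybar},
\[ |Yy-n\xi|^2\le-(Y\bar y-nF)^2\le\alpha(Y)(h_{\bar\omega}(y)+c)+2n\,h_{Y^\dagger F+\mathbf u}(y), \]
where $u_v(y)=\int G_v^+(\cdot,y)\,c_1(Y^\dagger F)_v$. These functions are continuous and vanish for almost all $v$. Moreover, $F\cdot\mathbf u=b(Y)/(2g-2)$.

The two ends of this inequality are heights of adelic line bundles. By a theorem of Qu and Yin \cite{QY}, a bundle of nonnegative essential minimum is pseudo-effective. So the inequality persists on intersecting with $F$:
\[ F\cdot Q_{Y^\dagger Y}\le\alpha(Y)(2g-2)F^2+2n\,(F\cdot Y^\dagger F+F\cdot\mathbf u). \]
The last term is $o(1)$ by Proposition~\ref{prop:c}.
\end{proof}

\begin{lemma}\label{lem:flux}
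If $\ell$ is good and $Z$ is a component with $d(Z)\le L^2$, then $a(\bar Z)\sim a(Z)$.
\end{lemma}

\begin{proof}
Let $\zeta$ be the Berkovich point of $C$ defined by $C_0$. Counted with multiplicity, $Z\zeta$ has $a(Z)$ points, and $a(\bar Z)$ of them equal $\zeta$. The others are at distance at least $(\log\ell)/a(Z)$ from $\zeta$, because their ramification indices over $\Q_\ell$ are at most $a(Z)$. So there is a piecewise linear function $\psi$ at $\ell$, with values in $[0,1]$ and Dirichlet energy $\lesssim1$, which is $0$ at $\zeta$ and $1$ at these other points.

On $\tilde Z$, put $M=F_1/a(Z)-F_2/b(Z)$. Proposition~\ref{prop:c} gives $-M^2\lesssim1/g$. So $M\cdot p_2^*\psi=o(1)$ by Cauchy--Schwarz. On the other hand,
\[ M\cdot p_2^*\psi\ge\mu_\ell(\zeta)\bigl(1-a(\bar Z)/a(Z)\bigr)-(1-\mu_\ell(\zeta)), \]
and $\mu_\ell(\zeta)\to1$.
\end{proof}

\section{An arithmetic obstruction}\label{sec:bog}

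\subsection{Bundles that are positive on fibers}
We need a lower bound for the arithmetic volume when the metric is positive in only one direction. This is akin to the arithmetic Bogomolov inequality; see \cite{Zh26} for a related statement.

\begin{proposition}\label{prop:vol}
Let $V$ be an integrable adelic line bundle on $C\times C$ that is geometrically nef. Suppose that there is a semipositive $A$ such that, for each $\epsilon>0$, the bundle $V+\epsilon A+p_1^*M$ is semipositive for some semipositive $M$ on $C$. Then $\vol(V)\ge V^3$.
\end{proposition}

\begin{proof}
By continuity, we may assume that $V$ is rational and geometrically ample, and that $V+p_1^*M$ is semipositive. We may extend the ground field to a number field $K$. We may also replace $M$ by a uniformly close semipositive bundle, keeping $V+p_1^*M$ fixed. So assume that $M$ comes from a model $\calC'$ at the finite places.

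There is a finite morphism $f:\calC'\to\mathbb P^1_{\calO_K}$ \cite{CMPT}. Enlarging $K$, give $\calO(1)$ the canonical metric of a Latt\`es map with good reduction everywhere. Its pullback $A_0$ is nef and satisfies $A_0^2=0$. It is ample on $\calC'$, and its archimedean curvature is smooth and positive away from finitely many points. Approximating $M$ again, assume that its curvature is smooth and vanishes near those points. Then $nA_0-M$ is semipositive for large $n$.

Put $A_2=np_1^*A_0$. For a large constant $t$, the bundle $A_1=V+A_2+t$ is nef. Yuan's inequality \cite[Theorem 2.2]{Yu08} gives
\[ \vol_\chi(V+t)\ge A_1^3-3A_1^2A_2=(V+t)^3, \]
where the equality uses $A_0^2=0$. As $V$ is geometrically ample, removing $t$ changes both ends by the same amount. Finally, $\vol\ge\vol_\chi$.
\end{proof}

\subsection{Blowing up Frobenius}
Put $H=F_1+F_2$.

\begin{proposition}\label{prop:key}
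Let $\ell$ be good. Let $R\in\calE$ be symmetric, with $\|R\|_\infty\lesssim1$, $\|R\|^2\ll g\ell$ and $F\cdot Q_{R^2}\ll\ell m$. If $|\ip RZ|\le s\,d(Z)$ for every component $Z$, then $\ip R{\pi_0}\le o(g\ell)$.
\end{proposition}

\begin{proof}
Put $t=\ip R{\pi_0}-s(\ell+1)$. We may assume that $t>0$. Then $u=t/(3g\ell)$ is positive and $O(1)$. The bundles $V=sH-P_R$ and $V_-=sH+P_R$ are geometrically nef by hypothesis. At $\ell$, they come from $\calC\times\calC$.

Let $r:\calC_{\F_\ell}\to C_0$ contract the tails. On the Cartier divisor $C_0\times\calC_{\F_\ell}$ of $\calC\times\calC$, consider the Cartier divisor $\Phi=(1\times r)^*\Phi_1$. It is the sum of $\Phi_1$ and $\ell$ copies of each tail, the latter lying in fibers of $p_1$. Thus
\[ V\cdot\Phi\le s(\ell+1)-\ip R{\pi_0}=-t. \]
The normal bundle of $\Phi$ has degree $\Phi_1^2+C_0^2\ge-3g\ell$. Blow up $\Phi$, with exceptional divisor $E$, and put $V_+=V-uE$. The blow-up formulas give
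\[ V_+^3-V^3=(-3u^2\,V\cdot\Phi+u^3\deg N_\Phi)\log\ell\ge\frac{2t^3}{(3g\ell)^2}. \]

We check that Proposition~\ref{prop:vol} applies to $V_\pm$. The bundle $\epsilon p_2^*Q\pm P_R+np_1^*Q$ is semipositive for large $n$. This handles $V_-$, and $V_+$ away from $\ell$. At $\ell$, it suffices to show that $V_+$ is nef on the fibers of $p_1$. On the strict transform of $\{x\}\times C_0$, its degree is at least $s(1-2\varepsilon_\ell)-u>0$. Over a tail contained in $\Phi$, the conormal bundle is an extension of trivial line bundles, so $-E$ is nef there. Every other curve in a fiber is contracted by the blow-up or is disjoint from $E$. Hence $\vol(V_\pm)\ge V_\pm^3$.

Put $A=(sH)^3=6s^3F^2\ge g^{2-o(1)}$, and write $V_\pm^3=A(1+x_\pm)$. Since $H^2P_R=0$ and $HP_R^2=-2F\cdot Q_{R^2}$, Lemma~\ref{lem:cube} gives $A|x_\pm|\lesssim g$. In particular, both bundles are big. Log-concavity of the arithmetic volume \cite{Yu09} gives
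\[ \vol(V_+)^{1/3}+\vol(V_-)^{1/3}\le\vol(2sH-uE)^{1/3}\le2A^{1/3}. \]
Hence $A(x_++x_-)\le O(Ax_+^2+Ax_-^2)\le g^{o(1)}$. In this sum the terms $\pm P_R^3$ cancel, which leaves
\[ \frac{2t^3}{(3g\ell)^2}\le12s\,F\cdot Q_{R^2}+g^{o(1)}\ll g\ell\,m^{-9}. \]
So $t=o(g\ell)$.
\end{proof}

\section{Lifting Frobenius}\label{sec:lift}

\subsection{The curves $Z_\ell$}
We can now construct the correspondences.

\begin{theorem}\label{thm:lift}
For each good $\ell$, there is a symmetric, geometrically irreducible curve $Z_\ell\subset C\times C$ over $\Q$ such that $\bar Z_\ell\ge\Phi_1+\Phi_{-1}$, $a(Z_\ell)\sim\ell$ and $\|Z_\ell-T_\ell\|^2=o(g\ell)$.
\end{theorem}

\begin{proof}
Write $T=T_\ell$ and $T_0=\sqrt\ell(e_1+e_{-1})$. Then $\|T-T_0\|^2=o(g\ell)$.

\emph{Step 1: $T$ is close to a difference of correspondences.} Let $R$ be the point nearest to $T$ in the closed convex set
\[ \{S\in\calE: |\ip SZ|\le s\,d(Z)\text{ for every component }Z\}. \]
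This set contains $0$ and is stable under $\dagger$. So $R$ is symmetric and $\|R\|^2\le\ip RT\le\|T\|^2$. By \eqref{eq:adj}, the only constraints that matter near $R$ have $d(Z)\ll\ell m^{20}$, and they involve finitely many classes. Hence
\[ T-R=Y_+-Y_-, \]
where $Y_\pm$ is a correspondence whose components satisfy $\ip RZ=\pm s\,d(Z)$. Pairing with $R$ gives $s\,d(Y_++Y_-)\ll g\ell$. So both $Y_\pm$ have size at most $L^2$.

They have no common component, so $\ip{Y_+}{Y_-}\le L^4$ by \eqref{eq:int}. Therefore $\|Y_\pm\|^2\ll g\ell$, and $\alpha(Y_\pm)\ll\ell$ by Lemma~\ref{lem:norm}. Since $R^2\le3(T^2+Y_+^\dagger Y_++Y_-^\dagger Y_-)$, Proposition~\ref{prop:cost} gives $F\cdot Q_{R^2}\ll\ell m$. Proposition~\ref{prop:key} now applies, and
\[ \|R\|^2\le\ip RT=2\ip R{\pi_0}+o(g\ell)\le o(g\ell). \]

\emph{Step 2: $Y_-$ is negligible.} Decompose $\bar Y_-$ as in Lemma~\ref{lem:DV}. Only $y_{-1},y_0,y_1$ can be nonzero, and they are $O(\sqrt\ell)$. By \eqref{eq:gram} and part (2) of that lemma,
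\[ \ip{Y_-}T=g\sqrt\ell\,(y_1+y_{-1})+o(g\ell)\ge-o(g\ell). \]
Hence $\|Y_-\|^2=\ip{Y_-}{Y_++R-T}\le o(g\ell)$, and so $\|Y_+-T\|^2=o(g\ell)$.

\emph{Step 3: $Y_+$ is essentially one curve.} Decompose $\bar Y_+$ in the same way. Pairing with $e_3$ and $e_{-3}$ shows that $\Phi_1$ and $\Phi_{-1}$ both have coefficient $1+o(1)$. The rest of $\bar Y_+$ is effective and has squared norm $o(g\ell)$. By Lemma~\ref{lem:DV}(3), its invariant $\alpha$ is $o(\ell)$.

Write $Y_+=\sum c_iZ_i$, and let $n_i$ be the multiplicity of $\Phi_{-1}$ in $\bar Z_i$. Since $a(\Phi_{-1})=\ell$ and $a(\Phi_1)=1$, we have shown that
\[ \sum c_in_i\sim1,\qquad\sum c_i^2\,a(\bar Z_i)=\ell\sum c_i^2n_i+o(\ell). \]
By Lemmas~\ref{lem:flux} and~\ref{lem:norm} and \eqref{eq:mom}, we have $\sum c_i^2a(\bar Z_i)\sim\alpha(Y_+)\sim\ell$. So $\sum c_i^2n_i\sim1$ as well. The $n_i$ are nonnegative integers, so some component $Z$ has $n_i=1$ and $c_i\sim1$.

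Now $a(Z)\ge\ell$ and $\alpha(Y_+)\sim\ell$. Hence $a(Z)\sim\ell$, and the other components contribute $o(\ell)$ to $\alpha(Y_+)$. Thus $\|Z-T\|^2=o(g\ell)$. The same holds for $Z^\dagger$, so $Z\cdot Z^\dagger<0$ and $Z=Z^\dagger$.

Finally, the geometric components of $Z$ are conjugate. One of them specializes to a divisor containing $\Phi_{-1}$, and so has degree at least $\ell>a(Z)/2$. Hence there is only one.
\end{proof}

\subsection{Monodromy and commutation}
Let $x$ be a geometric generic point of $C_\CC$, with field $\CC(x)$. Let $G_\ell$ be the Galois group over $\CC(x)$ of the set $Z_\ell x$.

\begin{lemma}\label{lem:mono}
The group $G_\ell$ contains an $\ell$-cycle and is $2$-transitive. We have $Z_\ell^2=a(Z_\ell)\Delta+Z_\ell'$, where $Z_\ell'$ is a reduced, geometrically irreducible curve whose Galois closure over $\CC(x)$ has degree divisible by $\ell$. The number of points in $Z_\ell^rx$ is unbounded in $r$. Finally, $\Tr(Z_\ell-T_\ell)^4=o(g\ell^2)$.
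\end{lemma}

\begin{proof}
Write $Z=Z_\ell$, $T=T_\ell$ and $a=a(Z)$, so that $\ell<a<2\ell$. Fix an extension of the $\ell$-adic valuation to $\CC$. Then $C_0$ defines a valuation of $\CC(x)$. Following $\Phi_{-1}$ $r$ times gives a point of $Z^rx$ and an extension of this valuation with residue degree divisible by $\ell^r$. This proves the assertions about $Z^rx$ and about the Galois closure. It also shows that $\ell$ divides $|G_\ell|$.

As $a<2\ell$, the group $G_\ell$ contains an $\ell$-cycle and is primitive. It is $2$-transitive by Jordan's theorem \cite[\S13]{Wie}. So $Z^2=a\Delta+nZ'$ with $Z'$ irreducible. Since $a(a-1)/n=a(Z')\ge\ell^2$, we have $n=1$.

By \eqref{eq:adj} and \eqref{eq:mom}, $\|Z^2\|^2\le(1+o(1))\|T^2\|^2$. As $T$ is central and $\|T\|_\infty\le2\sqrt\ell$, we also have $\ip{Z^2}{T^2}=\|ZT\|^2\sim\|T^2\|^2$. So $\|Z^2-T^2\|^2=o(g\ell^2)$. Conclude using $(Z-T)^2=Z^2-T^2-2T(Z-T)$.
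\end{proof}

\begin{lemma}\label{lem:comm}
If $q\le2L$ and $\ell\ge5L$ are good, then $Z_\ell\circ Z_q=Z_q\circ Z_\ell$ as divisors.
\end{lemma}

\begin{proof}
The order of $G_q$ is prime to $\ell$. So the elements of the absolute Galois group that fix $Z_qx$ pointwise induce a nontrivial normal subgroup of $G_\ell$. This subgroup is transitive, by primitivity. Hence each of the two composites is a multiple of one irreducible curve. They have the same degrees, so it suffices to show that their intersection number is negative.

By Lemma~\ref{lem:mono} and H\"older's inequality, both classes are within $o(\sqrt{g\ell q})$ of $T_\ell T_q$. By the semicircle law, each of $U_{\ell,1}$ and $U_{q,1}$ has absolute value at least $1/10$ on nine tenths of the spectrum. So $\|T_\ell T_q\|^2\gg g\ell q$. Apply \eqref{eq:int}.
\end{proof}

\section{Uniformization}\label{sec:unif}

\subsection{The orbifold}
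Let $X=\sum Z_q$, summed over the good primes $q\le2L$. Let $\Omega_r$ be the field generated by the points of $X^ix$ for $0\le i\le r$, and put $\Omega=\bigcup\Omega_r$. These are Galois extensions of $\CC(x)$. The end of the next proof is a form of Bella\"iche's finiteness theorem for complete sets \cite{Bel}.

\begin{proposition}\label{prop:orb}
The extension $\Omega/\CC(x)$ is ramified over finitely many points of $C(\CC)$.
\end{proposition}

\begin{proof}
Fix a good prime $\ell\ge5L$, and put $Z=Z_\ell$. Every $Z_q$ in $X$ has degree less than $\ell$, so $[\Omega_r:\CC(x)]$ is prime to $\ell$. By Lemma~\ref{lem:mono}, $Z_\ell'$ is not a component of any power of $X$.

Let $\Sigma_r$ be the branch locus of $\Omega_r$, and let $\Sigma$ be that of $p_1:\tilde Z\to C$. Suppose that $(p,p')\in Z(\CC)$ with $p,p'\notin\Sigma$ and $p\notin\Sigma_r$. We claim that $p'\notin\Sigma_r$.

Choose $y\in Zx$ and a place at which $(x,y)$ specializes to $(p,p')$. The inertia groups over $\CC(x)$ and over $\CC(y)$ coincide. Let $\sigma$ belong to this group, and let $w\in X^iy$ with $i\le r$. By Lemma~\ref{lem:comm}, $w\in Zx'$ for some $x'\in X^ix$. Both $x'$ and $y$ are fixed by $\sigma$. If $\sigma w\ne w$, then $(w,\sigma w)$ is a generic point of $Z_\ell'$ lying on $X^{2i}$. This is impossible, which proves the claim.

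View $Z$ as a locally finite graph on $C(\CC)\setminus\Sigma$. By the claim, $\Sigma_r\setminus\Sigma$ is a union of finite connected components. Only finitely many components are adjacent to $\Sigma$. Any other finite component $S$ satisfies $p_1^*S=p_2^*S$ on $\tilde Z$.

Suppose that there are three such components $S_0,S_1,S_2$. For $i=1,2$, let $\tau_i$ be the differential of the third kind with imaginary periods and residue divisor $S_i/|S_i|-S_0/|S_0|$. By uniqueness of such differentials, $p_1^*\tau_i=p_2^*\tau_i$. So the nonconstant function $\tau_1/\tau_2$ is constant on $Z^rx$ for every $r$. This contradicts Lemma~\ref{lem:mono}. Hence $\bigcup\Sigma_r$ is finite.
\end{proof}

Give each point of $C(\CC)$ its ramification index in $\Omega$ as a weight, and remove the points of infinite index. Since $g\ge2$, the resulting orbifold is $\Gamma\backslash\mathfrak h$ for a lattice $\Gamma\subset\operatorname{PSL}_2(\R)$.

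The field $\Omega$ is unchanged if we replace $x$ by a point of $Z_qx$. So, weighting $\tilde Z_q$ by its ramification indices in $\Omega$, both of its projections are orbifold coverings. Thus $Z_q$ is given by a double coset $\Gamma\gamma_q\Gamma$ in the commensurator of $\Gamma$. By symmetry we may take $\gamma_q^2\in\Gamma$.

The group $\Lambda_q=\langle\Gamma,\gamma_q\rangle$ is not discrete, because the sets $Z_q^rx$ have unbounded size. By Margulis's commensurator theorem \cite{Mar}, $\Gamma$ is arithmetic. So $\Lambda_q\subset B^\times_{>0}/k^\times$, where $B$ is a quaternion algebra over a totally real field $k\subset\R$.

\subsection{The quaternion algebra}

\begin{lemma}\label{lem:tree}
The group $\Lambda_q$ is unbounded at exactly one finite prime $\mathfrak q$ of $k$. This prime has norm $q$, and $\Lambda_q/\Gamma$ is the vertex set of the tree of $\PGL_2(k_{\mathfrak q})$, with adjacency given by $Z_q$.
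\end{lemma}

\begin{proof}
Write $\gamma=\gamma_q$ and $a=a(Z_q)$. As $\Lambda_q$ is finitely generated and not discrete, it is unbounded at some prime $\mathfrak q$, necessarily split in $B$. Let $n$ be its norm. The fixed sets of $\Gamma$ and $\gamma\Gamma\gamma^{-1}$ in the tree are nonempty and disjoint, and $\gamma$ exchanges them. Let $[o,\gamma o]$ be the shortest segment joining them.

The group $\Gamma$ moves the initial direction of this segment. This gives a nonconstant equivariant map from $\Gamma/(\Gamma\cap\gamma\Gamma\gamma^{-1})$ to the set of directions at $o$. It is injective, because $G_q$ is primitive. So $o$ is a vertex and $a\le n+1$. Moreover, paths without backtracking in the $a$-regular graph $\Lambda_q/\Gamma$ map to geodesics.

Let $t=\operatorname{dist}(o,\gamma o)$. The endpoint of such a path of length $r$ has at most $a(a-1)^{r-1}$ images under $\Gamma$. By strong approximation, the closure of $\Gamma$ in $\PGL_2(k_{\mathfrak q})$ is open, so the endpoint has $\gg_\Gamma n^{rt}$ images. Hence $t=1$ and $a=n+1$, and the graph maps isomorphically to the tree. The same count in a product of two trees excludes a second prime.

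Finally, $G_q\subset\PGL_2(\F_n)$ contains a $q$-cycle on $\mathbb P^1(\F_n)$, which has one or two fixed points. So $n\in\{q,q+1\}$. As $q+1$ is not a power of $2$, we have $n=q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first show that $k=\Q$. Let $\sigma\in\operatorname{Aut}(\CC)$. Conjugation by $\sigma$ carries the tower of Shimura curves for $B/k$ to a tower for a quaternion algebra over $\sigma k$, and carries Hecke correspondences at $\mathfrak q$ to those at $\sigma\mathfrak q$ \cite{DN,MS}. Our orbifold and the curves $Z_q$ are defined over $\Q$. Since $k$ is an invariant of the commensurability class, $\sigma k=k$. By the uniqueness in Lemma~\ref{lem:tree}, $\sigma\mathfrak q=\mathfrak q$. So $k/\Q$ is Galois, and every good prime $q\le2L$ is totally ramified in $k$.

Suppose that $k\ne\Q$. Then the logarithm of its root discriminant is $\gg L$. On the other hand, $\Gamma$ has no cusps. Every elliptic point is a branch point of $\tilde Z_q\to C$, since a nontrivial torsion element of $\PGL_2(\Z_q)$ is nontrivial modulo $q$. By adjunction there are $\lesssim g$ branch points, so $\Gamma$ has covolume $\lesssim g$. Borel's volume formula \cite{Borel} and the class number bound $h_k\le e^{O([k:\Q])}d_k$ show that the covolume is at least $e^{-O([k:\Q])}d_k^{1/2}$. So the logarithm of the root discriminant is $O(\log g)=o(L)$, a contradiction.

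Thus $k=\Q$. Take any good $\ell\le2L$ and put $\Lambda=\Lambda_\ell$. By Lemma~\ref{lem:tree}, $\Lambda$ is a lattice in $\operatorname{PSL}_2(\R)\times\PGL_2(\Q_\ell)$ that is bounded at all other primes. So it is commensurable with $\calO[1/\ell]^1$. Its vertex stabilizer is $\Gamma$, and its Hecke correspondence is $Z_\ell$. The members of our sequence therefore eventually satisfy the conclusion of the theorem, contrary to their choice.
\end{proof}

\subsection{Current limitations}
We have not computed $\eta$ or $g_*$, and the argument says nothing about the curves of genus at most $7$ left undecided in \cite{AH}. Squarefreeness is used only in Proposition~\ref{prop:fal}. Extending that bound to all $N$ would remove the height hypothesis from Theorem~\ref{thm:main}.

\appendix
\section{Faltings heights in a modular isogeny class}\label{app}

\begin{proof}[Proof of Proposition~\ref{prop:fal}]
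Bost's bound $h(A')\ge-O(\dim A')$ lets us assume that $A$ is isogenous to $J_0(N)$.

First consider $J_0(N)$ itself. Its N\'eron differentials have integral $q$-expansions, determined by the coefficients $a_n$ with $n\le N^2$. Integrating over $\operatorname{Im}z>1/n$ gives $|a_n(f)|\ll n\|f\|_{L^2}$. Hadamard's inequality then gives $h(J_0(N))\le O(N^{1+\epsilon})$. It remains to join every $A$ to one fixed variety by isogenies of degree $\exp O(N^{1+\epsilon})$.

Let $\mathbb T$ be generated by the $T_n$ with $(n,2N)=1$, and let $\tilde{\mathbb T}=\prod_f\calO_f$ be its normalization. Sturm's bound and Hadamard's inequality give $\log\operatorname{disc}\mathbb T\ll N^{1+\epsilon}$. For $q\nmid2N$, the operator $T_q$ reduces modulo $q$ to the endomorphism $\pi+\pi^\dagger$. It is therefore an endomorphism of $A$, since a morphism of finite flat group schemes over $\Z_q$ that vanishes modulo $q$ is zero \cite{Ray}.

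Let $\tau$ be the number of divisors of $N$, and put $M=H_1(A,\Z)$. Locally, after an unramified extension of scalars, $\tilde{\mathbb T}M$ is generated by $2\tau$ elements of $M$. So $[\tilde{\mathbb T}M:M]\le[\tilde{\mathbb T}:\mathbb T]^{2\tau}$. We may thus assume that $A=\prod B_f$, where $B_f$ is isogenous to $E_f^{e_f}$ with $e_f\le\tau$. Here $E_f$ is a fixed simple factor, and $\calO_f$ acts on both $B_f$ and $E_f$.

Let $\lambda\mid p$ be a prime of $\calO_f$, and let $T=T_\lambda E_f$. Let $n=n_\lambda$ be maximal such that $T/\lambda^nT$ has a Galois-stable line. Using the eigenlines of complex conjugation, we see that the $\calO_{f,\lambda}$-algebra generated by Galois contains $8\lambda^n\End(T)$. By Faltings's theorem, $8\lambda^n$ kills the cokernel of
\[ T\otimes_{\calO_f}\Hom(E_f,B_f)\longrightarrow T_\lambda B_f. \]
By Minkowski's bound, $\Hom(E_f,B_f)$ has a free submodule of index at most $(\operatorname{disc}\calO_f)^{1/2}$. So it suffices to prove that $\sum_\lambda n_\lambda\log N\lambda\ll\dim E_f\cdot\log N$.

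Suppose that $n>0$, and let $\psi$ be the character of the line. The variety $E_f$ is semistable. If $T$ came from a local-local $p$-divisible group over $\Z_p$, then $T/\lambda T$ would be irreducible. So, on inertia at $p$, $T$ is an extension of the trivial character by the cyclotomic character $\chi$. Inertia at the other primes is unipotent.

It follows that, modulo $\lambda^{\lceil n/2\rceil}$, one of $\psi$ and $\psi\chi^{-1}$ is everywhere unramified, and hence trivial. Thus $\lambda^{\lceil n/2\rceil}$ divides the nonzero integer $1+q-a_q(f)$ of $\calO_f$ for every prime $q\nmid pN$. Taking norms for the two smallest primes $q\nmid N$ gives the required bound.
\end{proof}

\begin{thebibliography}{BGGP05}
\bibitem[APS26]{APS} N. Ad\v{z}aga, O. P\u{a}durariu and F. Saia, \emph{Unexpected isogenies and isomorphisms between quotients of modular and Shimura curves}, arXiv:2611.36132.
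\bibitem[AH26]{AH} E. Assaf and S. Hashimoto, \emph{Hyperelliptic Atkin--Lehner quotients of Shimura curves}, arXiv:2606.25153.
\bibitem[BGGP05]{BGGP} M. Baker, E. Gonz\'alez-Jim\'enez, J. Gonz\'alez and B. Poonen, \emph{Finiteness results for modular curves of genus at least 2}, Amer. J. Math. 127 (2005).
\bibitem[Bel23]{Bel} J. Bella\"iche, \emph{On self-correspondences on curves}, Algebra Number Theory 17 (2023).
\bibitem[Bor81]{Borel} A. Borel, \emph{Commensurability classes and volumes of hyperbolic 3-manifolds}, Ann. Scuola Norm. Sup. Pisa 8 (1981).
\bibitem[CMPT17]{CMPT} T. Chinburg, L. Moret-Bailly, G. Pappas and M. Taylor, \emph{Finite morphisms to projective space and capacity theory}, J. reine angew. Math. 727 (2017).
\bibitem[Del87]{Deligne} P. Deligne, \emph{Le d\'eterminant de la cohomologie}, Contemp. Math. 67 (1987).
\bibitem[DN67]{DN} K. Doi and H. Naganuma, \emph{On the algebraic curves uniformized by arithmetical automorphic functions}, Ann. of Math. 86 (1967).
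\bibitem[DV83]{DV} V. Drinfeld and S. Vl\u{a}du\c{t}, \emph{Number of points of an algebraic curve}, Funct. Anal. Appl. 17 (1983).
\bibitem[Gub10]{Gubler} W. Gubler, \emph{Non-archimedean canonical measures on abelian varieties}, Compos. Math. 146 (2010).
\bibitem[Iha79]{Ihara} Y. Ihara, \emph{Congruence relations and Shimura curves}, Proc. Sympos. Pure Math. 33, part 2 (1979); II, J. Fac. Sci. Univ. Tokyo 25 (1979).
\bibitem[Mar91]{Mar} G. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.
\bibitem[MS10]{MS} J. Milne and J. Suh, \emph{Nonhomeomorphic conjugates of connected Shimura varieties}, Amer. J. Math. 132 (2010).
\bibitem[MuS09]{MuS} M. R. Murty and K. Sinha, \emph{Effective equidistribution of eigenvalues of Hecke operators}, J. Number Theory 129 (2009).
\bibitem[QY22]{QY} B. Qu and H. Yin, \emph{Arithmetic Demailly approximation theorem}, arXiv:2208.13230.
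\bibitem[Rap26]{Rap} A. Rapinchuk, \emph{The congruence subgroup property for $S$-arithmetic subgroups of simple algebraic groups when $S$ has positive Dirichlet density}, arXiv:2603.27472.
\bibitem[Ray74]{Ray} M. Raynaud, \emph{Sch\'emas en groupes de type $(p,\dots,p)$}, Bull. Soc. Math. France 102 (1974).
\bibitem[Ser70]{Serre} J.-P. Serre, \emph{Le probl\`eme des groupes de congruence pour $\mathrm{SL}_2$}, Ann. of Math. 92 (1970).
\bibitem[Wie64]{Wie} H. Wielandt, \emph{Finite permutation groups}, Academic Press, 1964.
\bibitem[Yua08]{Yu08} X. Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. 173 (2008).
\bibitem[Yua09]{Yu09} X. Yuan, \emph{On volumes of arithmetic line bundles}, Compos. Math. 145 (2009).
\bibitem[YZ17]{YZ} X. Yuan and S.-W. Zhang, \emph{The arithmetic Hodge index theorem for adelic line bundles}, Math. Ann. 367 (2017).
\bibitem[Zha95]{Zh95} S.-W. Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. 4 (1995).
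\bibitem[Zha10]{Zh10} S.-W. Zhang, \emph{Gross--Schoen cycles and dualising sheaves}, Invent. Math. 179 (2010).
\bibitem[Zha26]{Zh26} S.-W. Zhang, \emph{Heights and energies of nef line bundles. II. Fibrations over curves}, arXiv:2611.23739.
\end{thebibliography}
\end{document}
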